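\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\bar\rho}
\DeclareMathOperator{\udiv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Mean field limit up to blow-up]{Mean field limit with optimal rates for singular attractive kernels up to the blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove propagation of chaos for $N$ Brownian particles interacting through an even potential with $|\nabla V(x)|\le A/|x|$, on the torus or in the whole space, in dimension $d\ge2$. There is no cut-off and no restriction on $A$, and the result holds as long as the limit is regular. In particular we derive the Patlak--Keller--Segel equation with critical or supercritical mass up to its blow-up time, as conjectured by Bresch, Jabin and Wang. The $k$-particle marginals converge at the rate $k/N$ in total variation. After discarding an event of probability $O(e^{-cN})$, they converge at the rate $k^2/N^2$ in relative entropy. Both rates hold for all $k\le N$ and are optimal.
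\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article answers two questions raised in the conclusion of \cite{BJW}: whether the mean field limit for attractive logarithmic interactions persists in the supercritical regime until blow-up, and what its optimal rate is.

Let $\D$ be the torus $\Pi^d=\R^d/\mathbb Z^d$ or the space $\R^d$, with $d\ge2$, and let $\sigma>0$. We study the system
\begin{equation}\label{sys}
dX_i=b_i(X)\,dt+\sqrt{2\sigma}\,dB_i,\qquad b_i(X)=\frac1N\sum_{j\ne i}K(X_i-X_j),
\end{equation}
for $1\le i\le N$, driven by independent Brownian motions. Here $K=-\nabla V$, with $K(0)=0$, and our only assumption on the potential is
\begin{equation}\label{hypV}
V\in C^1(\D\setminus\{0\})\ \text{is even},\qquad |\nabla V(x)|\le \frac A{|x|}.
\end{equation}
The main example is
\begin{equation}\label{log}
V(x)=\lambda\log|x|+V_e(x),\qquad\lambda>0,
\end{equation}
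where $V_e=0$ on $\R^d$, while on the torus $V_e$ is a smooth correction making $V$ periodic. The expected limit is
\begin{equation}\label{MF}
\partial_t\br+\udiv(\br\,K\star\br)=\sigma\Delta\br,\qquad \br(0)=\br^0 .
\end{equation}
For \eqref{log} and $d=2$ this is the Patlak--Keller--Segel equation. In the plane its solutions are global if $\lambda<4\sigma$, and those with a finite second moment blow up if $\lambda>4\sigma$, see \cite{BDP}. In the second case the particle system also explodes almost surely \cite{FT}. A derivation of \eqref{MF} must then show that the particles do not collapse before the equation does.

We consider solutions of \eqref{MF} on $[0,T]$ such that
\begin{equation}\label{hyprho}
\br>0,\qquad\int_\D\br=1,\qquad \nabla\log\br\in L^\infty(0,T;W^{1,\infty}(\D)).
\end{equation}
On the torus this is the assumption made in \cite{BJW}. For the potential \eqref{log} and $\nabla\log\br^0\in W^{2,\infty}$, it holds as long as $\br$ stays bounded, by Schauder estimates and the maximum principle for $\br/\br^0$. Thus $T$ can be any time smaller than the blow-up time.

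Write $\rho_N(t)$ for the law of $(X_1,\dots,X_N)$, $\rho_{N,k}(t)$ for that of $(X_1,\dots,X_k)$, and $\br_N=\br^{\otimes N}$. The following statement is part of our main result, Theorem~\ref{Main}.

\begin{theorem}\label{PKS}
Let $V$ be given by \eqref{log} with any $\lambda>0$, and let $\br$ solve \eqref{MF} with \eqref{hyprho}. Let the initial positions be independent with law $\br^0$. There are $C,c>0$ such that, for $N$ large, \eqref{sys} has a solution which exists on all of $[0,T]$ with probability at least $1-Ce^{-cN}$. However it is continued on the remaining event,
\[
\sup_{t\le T}\|\rho_{N,k}(t)-\br(t)^{\otimes k}\|_{TV}\le C\,\frac kN\qquad\text{for all }1\le k\le N.
\]
\end{theorem}

Bresch, Jabin and Wang \cite{BJW} obtained the bound $Ck^{1/2}N^{-\theta}$, for some $\theta>0$, on the torus and for $\lambda<2d\sigma$. Their modulated free energy combines the methods of \cite{JW} and \cite{Se}. Chodron de Courcel, Rosenzweig and Serfaty \cite{CRS} made the convergence uniform in time at high temperature. In the plane, subsequential convergence to weak solutions was proved by Fournier and Jourdain \cite{FJ} for $\lambda<\sigma$ and by Tardy \cite{Ta1} for $\lambda\le4\sigma$. Systems with a cut-off are treated for instance in \cite{ORT}. We know of no earlier mean field limit for \eqref{sys} itself when $\lambda>2d\sigma$.

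The exponent $\theta$ in \cite{BJW} comes from an estimate on a partition function. Delgadino, Gvalani and Rosenzweig recently bounded the attractive partition function uniformly in $N$, first for small $\lambda/\sigma$ \cite{DGR1}, and then, for the uniform reference measure, below the sharp logarithmic Hardy--Littlewood--Sobolev constant \cite{DGR2}. However, even an optimal bound on the $N$-particle entropy gives only $\sqrt{k/N}$ for the marginals through subadditivity. The rate $k/N$ was found by Lacker \cite{La} for regular interactions; see also \cite{HR} for $L^2$ norms and \cite{Zh} for R\'enyi divergences. S.~Wang \cite{Wa} extended it to the vortex model, at high temperature or for short times. Duerinckx and Jabin \cite{DJ} obtained the rate $1/N$ for fixed $k$ and a class of square-integrable kernels. These results do not cover the Patlak--Keller--Segel kernel.

Our proof has two parts. We first kill the system when a small ball contains too many particles, and propagate an $L^p$ version of the modulated free energy, with $p$ decreasing in time. Unlike the entropy, this quantity can only decrease under killing, and it shows in turn that killing is exponentially unlikely. We then show that the same $N$-particle bound controls every correlation of order at least four. The sharp local rate is thereby reduced to the correlations of order one, two and three.

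Section~\ref{sec:main} states the main theorem, gives the steps of its proof and establishes the $L^p$ bound. Section~\ref{sec:LD} contains the partition function estimate and Section~\ref{sec:cor} the correlation estimates. The appendix constructs the particle system and proves its uniqueness.

\section{Localized modulated functional and main quantitative result}\label{sec:main}

\subsection{Localization and the modulated Gibbs measure}

After rescaling time and $V$ we take $\sigma=1$, and we may assume $A\ge1$. Unless stated otherwise, constants $C,c>0$ depend only on $d$, $A$, $T$ and the norm in \eqref{hyprho}. By \eqref{hyprho}, $L=\sup\br\le C$, $|\partial_t\br|\le C\br$, and
\begin{equation}\label{v}
\partial_t\br+\udiv(\br v)=0,\qquad v=K\star\br-\nabla\log\br\in L^\infty(0,T;W^{1,\infty}).
\end{equation}
For a small constant $c_d$ depending only on $d$, set
\[
\delta=\frac1{32A},\qquad r=\min\Big(\frac1{16},\Big(\frac{c_d\delta^4}{L}\Big)^{1/d}\Big),\qquad \ell(x)=\log\frac{er}{|x|}\;\ind_{|x|<r},
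\]
and introduce the open set of configurations
\[
\Omega_N=\{X\in\D^N:\ \text{no closed ball of radius $r$ contains more than $\delta N$ of the $x_i$}\}.
\]
Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$, and a unit vector $\mathbf e$. For $0<s\le r$ let
\[
V^s(x)=V(x)-\chi(x/s)\,\big(V(x)-V(s\mathbf e)\big).
\]
Integrating $\nabla V$ along a radius and an arc gives $|V(x)-V(y)|\le A(4+|\log(|x|/|y|)|)$ for $0<|x|,|y|\le r$. Hence $V^s$ is even and $C^1$, it is constant on $B(0,s/2)$, and $|\nabla V^s(x)|\le C_dA/|x|$. For $0<\eps\le\min(r/2,1/N)$ we split the regularized potential as $V^\eps=U+V^r$. The short-range part $U$ satisfies
\begin{equation}\label{U}
|U(x)|\le4A\,\ell(x),\qquad|\nabla U(x)|\le C/|x|,
\end{equation}
uniformly in $\eps$. We denote by $b^\eps$ the drift associated with $V^\eps$.

The centering of a symmetric kernel $g$ is
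\[
g^\circ(x,y)=g(x,y)-\int g(x,z)\br(z)dz-\int g(z,y)\br(z)dz+\iint g\,\br^{\otimes2}.
\]
Viewing $U$ as the kernel $U(x-y)$, we define
\[
\mathcal E_N=\frac1{2N}\sum_{i\ne j}U^\circ(x_i,x_j),\qquad M_N=\br_N\,e^{-\mathcal E_N}.
\]
Up to an error $O(1/N)$, the modulated free energy of \cite{BJW} for the potential $U$ is $\frac1N\int f\log(f/M_N)$. We use instead the norm of $f/M_N$ in $L^q(M_N)$ for some $q>1$.

\subsection{The main quantitative theorem}

\begin{definition}
Let $\mathcal O\subset\D^N$ be open. A solution of \eqref{sys} in $\mathcal O$ is a continuous adapted process $X$, defined on some filtered probability space up to its exit time $\tau$ from $\mathcal O$, such that $\int_0^{t\wedge\tau}|b(X(s))|\,ds<\infty$ for all $t$ and \eqref{sys} holds on $[0,\tau]$. A continuation of $X$ is any process which agrees with $X$ before $\tau$.
\end{definition}

We take $\mathcal O=\Omega_N$ unless stated otherwise. We write $f_N(t)=\PP(X(t)\in\cdot\,,\ \tau>t)$ for the killed law and $\hat\rho_N(t)=f_N(t)/\PP(\tau>t)$ for the conditioned law. Their marginals are $f_{N,k}$ and $\hat\rho_{N,k}$. Finally $H(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ and $\mathcal H_N=H/N$.

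\begin{theorem}\label{Main}
Assume \eqref{hypV}, and let $\br$ solve \eqref{MF} with \eqref{hyprho}. There are $p>1$ and $C,c,N_0>0$ such that, for $N\ge N_0$ and every initial density, \eqref{sys} has a solution in $\Omega_N$, unique in law. If the initial density is $(\br^0)^{\otimes N}$, then
\begin{equation}\label{exit}
\PP(\tau\le T)\le Ce^{-cN},
\end{equation}
and for all $t\le T$ and $1\le k\le N$,
\begin{equation}\label{renyi}
\int_{\D^k}\Big(\frac{\hat\rho_{N,k}}{\br^{\otimes k}}\Big)^p\br^{\otimes k}\le1+C\frac{k^2}{N^2},\qquad H(\hat\rho_{N,k}\,|\,\br^{\otimes k})\le C\frac{k^2}{N^2}.
\end{equation}
Moreover the law $\rho_N$ of any continuation satisfies
\begin{equation}\label{TV}
\|\rho_{N,k}-\br^{\otimes k}\|_{TV}\le C\frac kN .
\end{equation}
\end{theorem}

\begin{remark}
By the superposition principle \cite[Theorem 2.5]{Tr}, a weakly continuous probability solution of the Liouville equation of \eqref{sys} with $b\rho_N\in L^1$ gives the time marginals of a solution of \eqref{sys}. So \eqref{TV} applies to all such solutions, including the entropy solutions of \cite{BJW} with this integrability.
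\end{remark}

The main estimate of \cite{BJW} allows general initial data. It involves the modulated energy
\[
\mathcal K_N(\rho)=\frac12\int d\rho\int_{x\ne y}V(x-y)\,(d\mu_N-d\br)^{\otimes2},\qquad\mu_N=\frac1N\sum_i\delta_{x_i}.
\]
Its counterpart here has no condition on $\lambda$, and has $N^{-1}$ in place of $N^{-\theta}$.

\begin{corollary}\label{general}
Under the assumptions of Theorem~\ref{Main}, let the initial density satisfy $h_N:=\mathcal H_N(\rho_N^0|\br_N(0))\le c$. Then for $t\le T$,
\[
\PP(\tau\le T)+\mathcal H_N(\hat\rho_N(t)|\br_N(t))\le C\Big(h_N+\frac1N\Big).
\]
On the torus the same bound holds for $|\mathcal K_N(\hat\rho_N(t))|$, with $C$ depending also on $\|V\|_{L^1}$.
\end{corollary}

For subcritical logarithmic potentials no conditioning is needed.

\begin{corollary}\label{subcritical}
Let $V$ be given by \eqref{log} with $\lambda<2d\sigma$, and assume \eqref{hyprho}. For $N$ large and every initial density, \eqref{sys} has a global solution, unique in law. The bounds \eqref{renyi}, and the bounds on $\mathcal H_N$ and $\mathcal K_N$ in Corollary~\ref{general}, hold with $\rho_N$ in place of $\hat\rho_N$. The constants now depend also on $V$.
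\end{corollary}

The rates cannot be improved.

\begin{Prop}\label{optimal}
Let $\D=\Pi^d$, $\br\equiv1$, $\rho_N^0\equiv1$, and let $V$ be non-constant and satisfy \eqref{hypV}. For each $t\in(0,T]$ there is $c_t>0$ such that, for $N$ large and $2\le k\le N$,
\[
\|\rho_{N,k}(t)-1\|_{TV}\ge c_t\frac kN,\qquad H(\hat\rho_{N,k}(t)|1)\ge c_t\frac{k^2}{N^2}.
\]
\end{Prop}

\subsection{Proof of Theorem \ref{Main}: the main steps}

$\bullet$ {\em Step 1: The particle system.} The following is proved in the appendix. We write $\E^\eps$ for expectations for the system with the bounded drift $b^\eps$ and the same initial law.

\begin{Prop}\label{wp}
Let $\mathcal O=\Omega_N$, or let $\mathcal O=\D^N$ with $V$ as in Corollary~\ref{subcritical}. For $N$ large and every initial density, \eqref{sys} has a solution in $\mathcal O$, unique in law. For every bounded continuous $\phi\ge0$,
\[
\E[\phi(X(t));\,\tau>t]\le\liminf_{\eps\to0}\E^\eps[\phi(X(t));\,\tau>t].
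\]
\end{Prop}

In the next steps the initial density is $(\br^0)^{\otimes N}$. By uniqueness, $f_N$ is then symmetric.

\medskip
$\bullet$ {\em Step 2: A localized partition function.} On $\Omega_N$ a particle interacts through $U$ with at most $\delta N$ others. The short-range interaction is therefore weak, whatever the value of $A$. Section~\ref{sec:LD} makes this precise.

\begin{Prop}\label{partition}
There is a universal $c_0>0$ such that, if $c_d$ is small enough, every symmetric kernel with $|g(x,y)|\le4A\,\ell(x-y)+c_0$ satisfies
\[
\int_{\Omega_N}\exp\Big(\frac1N\sum_{i\ne j}g^\circ(x_i,x_j)\Big)\br_N\le2 .
\]
If $|g(x,y)|\le\frac18\ell(x-y)+c_0$, the same holds with $\D^N$ in place of $\Omega_N$.
\end{Prop}

$\bullet$ {\em Step 3: The $N$-particle bound.} In Subsection~\ref{sec:evol} we deduce the central estimate.

\begin{Prop}\label{global}
There is $p_0\in(1,2)$ such that $\|f_N(t)/\br_N(t)\|_{L^{p_0}(\br_N(t))}\le10$ for all $t\le T$.
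\end{Prop}

$\bullet$ {\em Step 4: The exit time.} Let
\[
Q(X)=\frac1{N^2}\sum_{i,j}\chi_r(x_i-x_j),\qquad\chi_r=\chi(\cdot/4r).
\]
Outside $\Omega_N$ we have $Q>\delta^2$. On the other hand $\int Q\,\br_N\le N^{-1}+C_dLr^d\le\delta^2/4$, and moving one particle changes $Q$ by at most $2/N$. McDiarmid's inequality gives $\br_N(Q\ge\delta^2/2)\le e^{-cN}$. By H\"older's inequality and Proposition~\ref{global},
\begin{equation}\label{near}
\PP\big(Q(X(t))\ge\delta^2/2,\ \tau>t\big)\le Ce^{-cN},\qquad t\le T.
\end{equation}
Let $\mathcal L=\Delta+b\cdot\nabla$ be the generator. Since $K$ is odd,
\[
b\cdot\nabla Q=\frac1{N^2}\sum_{i\ne j}K(x_i-x_j)\cdot\big(\nabla\chi_r\star\mu_N(x_i)-\nabla\chi_r\star\mu_N(x_j)\big),
\]
which is bounded by \eqref{hypV}. So are $\Delta Q$ and $|\nabla Q|$, uniformly in $N$. Take a smooth $0\le\theta\le1$ which vanishes on $[0,\delta^2/2]$ and equals $1$ on $[\delta^2,\infty)$. Then $|\mathcal L\theta(Q)|\le C\,\ind_{Q\ge\delta^2/2}$. It\^o's formula and \eqref{near} give
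\[
\PP(\tau\le T)\le\E\,\theta\big(Q(X(T\wedge\tau))\big)\le\br_N(0)(Q\ge\delta^2/2)+Ce^{-cN},
\]
which proves \eqref{exit}.

\medskip
$\bullet$ {\em Step 5: The marginals.} Let $\varphi_p(z)=\min(z^2,|z|^p)$ for $1<p\le2$. Section~\ref{sec:cor} derives the following from Proposition~\ref{global} and \eqref{exit}.

\begin{Prop}\label{local}
Let $1<p<p_0$ and $u_{N,k}=f_{N,k}/\br^{\otimes k}$. Then for $N$ large, $t\le T$ and $1\le k\le N$,
\begin{equation}\label{phip}
\int_{\D^k}\varphi_p(u_{N,k}-1)\,\br^{\otimes k}\le C_p\frac{k^2}{N^2}.
\end{equation}
\end{Prop}

$\bullet$ {\em Step 6: Conclusion.} We have $\varphi_p(y+z)\le4\varphi_p(y)+4\varphi_p(z)$ and $\varphi_p(z)\le|z|^p$. Hence \eqref{phip} still holds after a perturbation of $u_{N,k}$ of size $Ce^{-cN}$ in $L^p(\br^{\otimes k})$. By \eqref{exit}, it thus holds for $u=\hat\rho_{N,k}/\br^{\otimes k}$. The inequality $u^p-1-p(u-1)\le C\varphi_p(u-1)$ gives the first bound in \eqref{renyi}. The second follows from Jensen's inequality, in the form $(p-1)\int u\log u\,\br^{\otimes k}\le\log\int u^p\br^{\otimes k}$. Pinsker's inequality and $\|\rho_N-\hat\rho_N\|_{TV}\le2\PP(\tau\le T)$ give \eqref{TV}.

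\subsection{Evolution of the modulated functional: proof of Proposition \ref{global}}\label{sec:evol}

Fix $N$ and $\eps$. For $\Lambda\ge0$ let $f$ solve
\begin{equation}\label{soft}
\partial_tf=\udiv(\nabla f-b^\eps f)-\Lambda\,\ind_{\Omega_N^c}f,\qquad f(0)=\br_N(0)\,\ind_{\Omega_N}.
\end{equation}
By the Feynman--Kac formula, $f\,\ind_{\Omega_N}$ dominates the killed law of the regularized system. Put $w=f/M_N$. The coefficients in \eqref{soft} are bounded, and $\mathcal E_N$ is bounded and Lipschitz. By Gaussian upper bounds and \eqref{hyprho}, $w$ is bounded, and the energy estimate puts it in $L^2(0,T;H^1(M_N))$. This justifies the computations below.

Define
\begin{gather*}
\psi(x,y)=\nabla U(x-y)\cdot(v(x)-v(y)),\qquad\Psi=\frac1{2N}\sum_{i\ne j}\psi^\circ(x_i,x_j),\\
F_i=b^\eps_i+\nabla_i\mathcal E_N-K\star\br(x_i),\qquad\Xi=\Psi+\frac12\sum_i|F_i|^2-\Lambda\,\ind_{\Omega_N^c}.
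\end{gather*}
By \eqref{v} and \eqref{U}, $|\psi|\le C$. The short-range force cancels in $F_i$:
\begin{equation}\label{F}
\begin{split}
F_i={}&-\frac1N\sum_{j\ne i}\big(\nabla V^r(x_i-x_j)-\nabla V^r\star\br(x_i)\big)\\
&+\Big(\nabla V-\frac{N-1}N\nabla V^\eps\Big)\star\br(x_i).
\end{split}
\end{equation}
The summands are bounded by $C$, and the last term is $O(1/N)$ because $\eps\le1/N$.

\begin{lemma}\label{evol}
For any $C^1$ function $q:[0,T]\to(1,2]$,
\[
\frac d{dt}\int w^qM_N\le(q-1)\int\Xi\,w^qM_N+q'\int w^q\log w\;M_N .
\]
\end{lemma}

\begin{proof}
Let $\mathbf v=(v(x_i))_{i\le N}$ and $D_t=\partial_t+\mathbf v\cdot\nabla$. By \eqref{v}, $D_tU^\circ(x_i,x_j)=\psi^\circ(x_i,x_j)$. Hence $D_t\mathcal E_N=\Psi$ and
\[
\partial_tM_N+\udiv(M_N\mathbf v)=-\Psi M_N .
\]
By the definition of $F$, we also have $\nabla f-b^\eps f=M_N\nabla w-f(\mathbf v+F)$. Thus \eqref{soft} becomes
\[
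M_ND_tw=\udiv(M_N\nabla w-M_NwF)+(\Psi-\Lambda\ind_{\Omega_N^c})\,wM_N .
\]
Multiplying by $qw^{q-1}$ and integrating by parts, we find
\[
\begin{split}
\frac d{dt}\int w^qM_N={}&q(q-1)\int\big(w^{q-1}F\cdot\nabla w-w^{q-2}|\nabla w|^2\big)M_N\\
&+\int\big((q-1)\Psi-q\Lambda\ind_{\Omega_N^c}+q'\log w\big)w^qM_N .
\end{split}
\]
The first integrand is at most $w^q|F|^2/4$, and $q\le2$.
\end{proof}

We next bound $Z(t)=\int e^{\alpha\Xi}M_N$ for a small $\alpha>0$, independent of $N$ and $\eps$. Proposition~\ref{partition} with $g=\alpha\psi-U$ gives $\int_{\Omega_N}e^{2\alpha\Psi-2\mathcal E_N}\br_N\le2$. Under $\br_N$ and given $x_i$, the summands in \eqref{F} are independent, centered and bounded. Convexity and Hoeffding's inequality give
\[
\int e^{\alpha\sum_i|F_i|^2}\br_N\le\frac1N\sum_i\int e^{\alpha N|F_i|^2}\br_N\le2 .
\]
By the Cauchy--Schwarz inequality, $\Omega_N$ contributes at most $2$ to $Z$. Its complement contributes at most $C_{N,\eps}e^{-\alpha\Lambda}$. We choose $\Lambda$ so large that $Z\le3$ on $[0,T]$.

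Set $Y=\int w^qM_N$, $\nu=w^qM_N/Y$ and $\mathsf h=\int\nu\log(\nu/M_N)$. The entropy inequality and the definition of $\nu$ give
\[
\int\Xi\,\nu\le\frac{\mathsf h+\log Z}\alpha,\qquad\int\nu\log w=\frac{\mathsf h+\log Y}q .
\]
As in Gross's proof of hypercontractivity \cite{Gr}, we choose $q$ so that $\mathsf h$ cancels:
\[
q'=-\frac{q(q-1)}\alpha,\qquad\text{namely}\qquad1-\frac1{q(t)}=\frac12e^{-t/\alpha}.
\]
Lemma~\ref{evol} then reads
\[
\frac d{dt}\,\frac{\log Y}q\le\frac{e^{-t/\alpha}}{2\alpha}\log3 .
\]
Also $Y(0)=\int_{\Omega_N}e^{\mathcal E_N}\br_N\le2$, by Proposition~\ref{partition}. Therefore $\|w\|_{L^{q(t)}(M_N)}\le5$.

Finally, for $1<s<q$, H\"older's inequality gives
\begin{equation}\label{holder}
\int_{\Omega_N}\Big(\frac f{\br_N}\Big)^s\br_N\le\|w\|_{L^q(M_N)}^s\Big(\int_{\Omega_N}e^{-\frac{s(q-1)}{q-s}\mathcal E_N}\br_N\Big)^{1-s/q}.
\end{equation}
For $s=2q/(q+1)$ the coefficient of $\mathcal E_N$ is $-2$, and the last integral is at most $2$. So $\|f\,\ind_{\Omega_N}/\br_N\|_{L^{p_0}(\br_N)}\le10$ with $p_0=2q(T)/(q(T)+1)$, uniformly in $\eps$. Proposition~\ref{wp} and duality transfer this bound to $f_N$.\qed

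\subsection{General initial data and the subcritical case}

\begin{proof}[Proof of Corollary \ref{general}]
Let $\PP$ and $f_N$ refer to the product initial law, and $\tilde\PP$ and $\tilde f_N$ to $\rho_N^0$. By uniqueness, the law of the stopped path under $\tilde\PP$ has density $(\rho_N^0/\br_N(0))(X(0))$ with respect to its law under $\PP$. Their relative entropy is thus $Nh_N$. By \eqref{exit},
\[
\tilde\PP(\tau\le T)\le\frac{Nh_N+\log2}{-\log\PP(\tau\le T)}\le C\Big(h_N+\frac1N\Big)\le\frac12 .
\]
The data processing inequality gives $\int\tilde f_N\log(\tilde f_N/f_N)\le Nh_N+1$, where the $1$ accounts for the killed mass. By Young's inequality $yz\le y\log y+e^z$ and Proposition~\ref{global},
\[
(p_0-1)\int\tilde f_N\log\frac{f_N}{\br_N}\le\int\tilde f_N\log\frac{\tilde f_N}{f_N}+\int\Big(\frac{f_N}{\br_N}\Big)^{p_0}\br_N\le Nh_N+C .
\]
Adding the two estimates and normalizing $\tilde f_N$ gives the bound on $\mathcal H_N$.

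On the torus $|V|\le4A\ell+C$. So the second part of Proposition~\ref{partition} applies to $g=\pm aV$ for a small $a>0$. Moreover
\[
\int_{x\ne y}V(x-y)(d\mu_N-d\br)^{\otimes2}=\frac1{N^2}\sum_{i\ne j}V^\circ(x_i,x_j)+O(1/N).
\]
The entropy inequality yields $|\mathcal K_N(\rho)|\le C(\mathcal H_N(\rho|\br_N)+1/N)$ for every law $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subcritical}]
Existence and uniqueness are in Proposition~\ref{wp}. Now $-\lambda\ell-C\le U\le C$, so $\mathcal E_N\le CN$. If $a>0$ and $a\lambda<2d$, convexity gives
\[
\int e^{-a\mathcal E_N}\br_N\le\frac{C^N}N\sum_i\int\exp\Big(\frac{a\lambda}2\sum_{j\ne i}\ell(x_i-x_j)\Big)\br_N\le C^N .
\]
Use Lemma~\ref{evol} with $\Lambda=0$, $q=2$ and $f(0)=\br_N(0)$. Since $\Xi\le CN$, we get $\int w^2M_N\le C^N$. Inequality \eqref{holder} on $\D^N$, with $s>1$ such that $\lambda s/(2-s)<2d$, and Proposition~\ref{wp} give $\|\rho_N/\br_N\|_{L^s(\br_N)}\le C^N$.

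We have $0\le\rho_N-f_N\le\rho_N$, and this difference has mass at most $Ce^{-cN}$. By interpolation, $\|(\rho_N-f_N)/\br_N\|_{L^p(\br_N)}\le Ce^{-cN}$ for $p>1$ close to $1$. The same bound passes to the marginals, and Step~6 gives \eqref{renyi} for $\rho_N$. General data are treated as in the previous proof, without killing.
\end{proof}

\section{Large deviation type estimates}\label{sec:LD}

We prove Proposition~\ref{partition}. For bounded kernels such estimates go back to \cite{JW}. The closest result is the short-range estimate under a local count bound in \cite{DGR2}, stated for the uniform measure on the torus; that paper also uses a random splitting of the indices. The direct proof below allows any bounded density. Its second step is a discrete form of the Brezis--Merle inequality \cite{BM}.

\medskip
$\bullet$ {\em Step 1: Decoupling.} Let $I\subset\{1,\dots,N\}$ be a uniformly distributed random subset. The sum $\sum_{i\ne j}g^\circ(x_i,x_j)$ is four times the expectation of $\sum_{i\in I,\,j\notin I}g^\circ(x_i,x_j)$. By Jensen's inequality it suffices to bound, for fixed $I$,
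\[
J=\int_{\Omega_N}\exp\Big(\sum_{i\in I}h(x_i)\Big)\br_N,\qquad h(x)=\frac4N\sum_{j\notin I}g^\circ(x,x_j).
\]
Of the constraint defining $\Omega_N$ we keep only that no ball of radius $r$ contains more than $\delta N$ of the points $(x_j)_{j\notin I}$. The variables $(x_i)_{i\in I}$ can then be integrated independently.

Write $\|\cdot\|_4$ for the norm of $L^4(\br)$. Since $Lr^d\le c_d\delta^4$ and $A\delta=1/32$, for $c_d$ small
\[
\sup_y\|g(\cdot,y)\|_4\le4A(C_dLr^d)^{1/4}+c_0\le2c_0 .
\]
Consequently $|g^\circ|\le|g|+6c_0$ and $\|g^\circ(\cdot,y)\|_4\le8c_0$.

\medskip
$\bullet$ {\em Step 2: Exponential integrability of $h$.} If $28c_0\le1$, then
\[
2|h(x)|\le2+\frac1{\delta N}\sum_{j\notin I}\ell(x-x_j).
\]
For each $x$, at most $\delta N$ terms of this sum are non-zero. By convexity,
\[
e^{2|h(x)|}\le e^2\Big(1+\frac1{\delta N}\sum_{j\notin I}\big(e^{\ell(x-x_j)}-1\big)\Big).
\]
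Since $d\ge2$, we have $\int(e^\ell-1)\,dx\le C_dr^d$. Therefore $\int e^{2|h|}\br\le e^2(1+C_dLr^d/\delta)\le16$. As $\int h\,\br=0$, it follows that
\[
\int e^h\br\le1+\frac12\int h^2e^{|h|}\br\le1+2\|h\|_4^2,\qquad J\le\int e^{2N\|h\|_4^2}\br_N .
\]

$\bullet$ {\em Step 3: Concentration.} Under $\br_N$, $h$ is a sum of at most $N$ independent centered functions, each of norm at most $32c_0/N$. Expanding the fourth power gives $\int\|h\|_4^4\,\br_N\le3(32c_0)^4N^{-2}$. Changing one $x_j$ changes $\|h\|_4$ by at most $64c_0/N$. McDiarmid's inequality gives
\[
\br_N\big(\sqrt N\|h\|_4>64c_0(1+s)\big)\le e^{-2s^2},\qquad s>0.
\]
Hence $J\le2$ if $c_0$ is a small enough universal constant.

For the second assertion of the proposition, repeat the argument with $\delta$ replaced by $1$ in Steps 1 and 2. The constraint is then void.\qed

\section{Correlation estimates}\label{sec:cor}

\subsection{Correlations of high order}

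Fix $t$, and let $E_i$ denote integration in $x_i$ against $\br$. Write $[k]=\{1,\dots,k\}$. The Hoeffding decomposition of a function $u$ on $\D^N$ is
\[
u=\sum_{P\subset[N]}u_P,\qquad u_P=\prod_{i\in P}(1-E_i)\prod_{i\notin P}E_i\,u .
\]
Set $S_zu=(\sum_Pz^{|P|}u_P^2)^{1/2}$ for $z>0$. In this subsection $\|\cdot\|_p$ is the norm of $L^p(\br_N)$. The next lemma is a form of Bourgain's square function inequality \cite{Bo}, and we include its short proof.

\begin{lemma}\label{square}
For $1<p\le2$ there is $\Gamma=\Gamma(p)>1$ such that
\[
\|S_{1/\Gamma}u\|_p\le\|u\|_p\le\|S_\Gamma u\|_p .
\]
\end{lemma}

\begin{proof}
Let $a,y$ belong to a Hilbert space, and put $\Theta(y)=|y|^2(|a|+|y|)^{p-2}$. By Taylor's formula, up to constants depending only on $p$,
\[
|a+y|^p-|a|^p-p|a|^{p-2}a\cdot y\asymp\Theta(y),\qquad(|a|^2+z|y|^2)^{p/2}-|a|^p\asymp\Theta(\sqrt z\,y).
\]
Moreover $\Theta(\sqrt zy)\le z^{p/2}\Theta(y)$ for $z\le1$, and the reverse inequality holds for $z\ge1$. So for $\Gamma$ large and any centered random vector $Y$,
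\[
\E\big(|a|^2+\Gamma^{-1}|Y|^2\big)^{p/2}\le\E|a+Y|^p\le\E\big(|a|^2+\Gamma|Y|^2\big)^{p/2}.
\]
Apply this in each variable in turn. At step $i$ the current vector-valued function $G$ is replaced by the pair $(E_iG,\Gamma^{\mp1/2}(G-E_iG))$.
\end{proof}

\begin{lemma}\label{tail}
If $u$ is symmetric and $n\le k\le N/\Gamma^2$, then
\[
\Big\|\sum_{P\subset[k],\,|P|\ge n}u_P\Big\|_p\le\Big(\frac{\Gamma^2k}N\Big)^{n/2}\|u\|_p .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{square}, the $p$-th power of the left-hand side is at most
\[
\int\Big(\sum_{P\subset[k],\,|P|\ge n}\Gamma^{|P|}u_P^2\Big)^{p/2}\br_N .
\]
By symmetry we may replace $[k]$ by a uniformly random set of cardinality $k$ and average. This set contains a given $P$ with probability at most $(k/N)^{|P|}$. Since $p/2\le1$, concavity gives the upper bound
\[
\int\Big(\sum_{|P|\ge n}\Big(\frac{\Gamma k}N\Big)^{|P|}u_P^2\Big)^{p/2}\br_N\le\Big(\frac{\Gamma^2k}N\Big)^{np/2}\|S_{1/\Gamma}u\|_p^p .
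\]
The other half of Lemma~\ref{square} concludes the proof.
\end{proof}

\subsection{Correlations of fixed order}

From now on $u=f_N/\br_N$. With $\xi_i=\delta_{X_i(t)}-\br(t)$, define
\[
G_n=u_{[n]}\,\br^{\otimes n}=\E\big[\ind_{\tau>t}\;\xi_1\otimes\dots\otimes\xi_n\big],\qquad\gamma_n=N^{n/2}G_n .
\]
Up to the killing, the $G_n$ are the linear correlations of Duerinckx and Jabin \cite{DJ}. As in their work, we improve a first bound by going back to the hierarchy. In this subsection $n$ is fixed, $N$ is large, and constants may depend on $n$ and on the exponents.

For $G$ defined on $[0,T]\times\D^n$ and $1\le q<\infty$ we use the norms
\[
|G(t)|_q=\big\|G(t)/(\br^0)^{\otimes n}\big\|_{L^q((\br^0)^{\otimes n})},\qquad[G]_q=\sup_{t\le T}|G(t)|_q .
\]
Since $\br(t)$ is comparable to $\br^0$, Proposition~\ref{global} and Lemma~\ref{tail} with $k=n$ give
\begin{equation}\label{apriori}
[\gamma_n]_{p_0}\le C .
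\end{equation}
By \eqref{hyprho}, translation by $h$ has norm at most $e^{C|h|}$ for $|\cdot|_q$. Hence, for $t\le2T$, the operators $e^{t\Delta}$ and $\sqrt t\,\nabla e^{t\Delta}$ are bounded. Integrating out one variable and tensorizing with $\br(t)$ are bounded operations too. So is
\[
\mathcal M_iG=K\star\br(x_i)\,G+\br(x_i)\int K(x_i-y)\,G|_{x_i=y}\,dy,
\]
by Schur's test and the bound $|K|\star\br\le C$.

The singular terms all involve the operator
\[
\mathcal D_{ij}B=\udiv_{x_i}\big(K(x_i-x_j)B\big)+\udiv_{x_j}\big(K(x_j-x_i)B\big),
\]
acting on functions $B$ which are symmetric in $(x_i,x_j)$. We define it as the limit obtained by truncating $K$ on small balls. This makes sense for every integrable $B$, because only the symmetric part $\phi$ of a test function contributes, and $K(x_i-x_j)\cdot(\nabla_i-\nabla_j)\phi$ is bounded.

\begin{lemma}\label{cancel}
For $1\le\tilde q<q<\infty$ there is $\kappa>0$ such that
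\[
|e^{t\Delta}\mathcal D_{ij}B|_{\tilde q}\le Ct^{\kappa-1}|B|_q,\qquad 0<t\le T.
\]
\end{lemma}

\begin{proof}
The heat flow in the other variables is bounded, so we only consider $x=(x_i,x_j)$. Let $\mathsf g_t$ be the heat kernel on $\D^2$ and $\mathsf k_t=(\nabla_1-\nabla_2)\mathsf g_t$. For $y=(y_1,y_2)$ put $y^*=(y_2,y_1)$. By symmetry,
\[
e^{t\Delta}\mathcal D_{ij}B(x)=\frac12\int K(y_1-y_2)\cdot\big(\mathsf k_t(x-y)-\mathsf k_t(x-y^*)\big)B(y)\,dy .
\]
Gaussian bounds on the first two derivatives of $\mathsf g_t$ give
\[
|\mathsf k_t(x-y)-\mathsf k_t(x-y^*)|\le\frac C{\sqrt t}\min\Big(1,\frac{|y_1-y_2|}{\sqrt t}\Big)\big(\mathsf g_{2t}(x-y)+\mathsf g_{2t}(x-y^*)\big).
\]
Thus for $0<\kappa\le1/2$,
\[
|e^{t\Delta}\mathcal D_{ij}B|\le Ct^{\kappa-1}e^{2t\Delta}\big(|y_1-y_2|^{-2\kappa}|B|\big).
\]
H\"older's inequality gives the result as soon as $2\kappa<d(1/\tilde q-1/q)$.
\end{proof}

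Let $B_n^{ij}$ be defined like $G_n$, with $\xi_i$ and $\xi_j$ replaced by $\delta_{X_i}$ and $\delta_{X_j}$. With hats marking omitted variables,
\begin{equation}\label{B}
B_n^{ij}=G_n+\big(\br(x_i)G_{n-1}(\hat x_i)+\br(x_j)G_{n-1}(\hat x_j)\big)+\br(x_i)\br(x_j)G_{n-2}(\hat x_i,\hat x_j).
\end{equation}
Each of the three terms is symmetric in $(x_i,x_j)$. We also write $\mathsf P_jG=\br(x_j)\int G\,dx_j$.

\begin{lemma}\label{hierarchy}
For $1\le n<N$,
\[
G_n(t)=-\int_0^te^{(t-s)\Delta}\Big(\sum_{i\le n}\udiv_{x_i}\mathcal M_iG_n+\mathcal R_n\Big)(s)\,ds+\mathcal Z_n(t),
\]
where $\|\mathcal Z_n(t)\|_{TV}\le2^n\PP(\tau\le T)$ and
\[
\begin{split}
\mathcal R_n={}&\sum_{i\le n}\int\mathcal D_{i,n+1}\Big(G_{n+1}-\frac nNB_{n+1}^{i,n+1}\Big)dx_{n+1}\\
&+\frac1N\sum_{i<j\le n}(1-\mathsf P_i-\mathsf P_j)\,\mathcal D_{ij}B_n^{ij}.
\end{split}
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a test function. Apply It\^o's formula on $[0,t\wedge\tau]$ to $\langle\xi_{i_1}\otimes\dots\otimes\xi_{i_n},e^{(t-s)\Delta}\phi\rangle$, averaged over all $n$-tuples of distinct indices. This is a smooth symmetric function of the configuration, so its drift is bounded. We may therefore compute with a truncated $K$ and remove the truncation by dominated convergence.

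The initial expectation vanishes by independence. The value at time $\tau$ on $\{\tau\le t\}$ defines $\mathcal Z_n$, and it is bounded by $2^n\|\phi\|_\infty$. The martingale parts of distinct $\xi_i$ are orthogonal, and the drift of $\xi_i$ is
\[
\Delta\xi_i-\udiv\Big(\frac1N\sum_{j\ne i}\delta_{X_i}K(\cdot-X_j)-\br\,K\star\br\Big).
\]
By exchangeability, the indices $j>n$ contribute to the $i$-th flux the term
\[
\Big(1-\frac nN\Big)\int K(x_i-x_{n+1})B^{i,n+1}_{n+1}\,dx_{n+1}.
\]
By \eqref{B}, this integral equals
\[
\int K(x_i-x_{n+1})G_{n+1}\,dx_{n+1}+\mathcal M_iG_n+(\br\,K\star\br)(x_i)\,G_{n-1}(\hat x_i).
\]
The last term cancels the contribution of $-\br\,K\star\br$. For $j\le n$, writing $\xi_j=\delta_{X_j}-\br$ shows that the contribution is $\frac1N(1-\mathsf P_j)[K(x_i-x_j)B_n^{ij}]$. Taking divergences and summing gives the formula.
\end{proof}

\begin{lemma}\label{low}
For all $n,m\ge0$ we can write $\gamma_n=\gamma_n'+\gamma_n''$, with symmetric terms such that
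\[
[\gamma_n']_q\le C\quad\text{for all }q<\infty,\qquad[\gamma_n'']_q\le CN^{-m/2}\quad\text{for all }q<p_0 .
\]
For $n=1$ we can arrange that $[\gamma_1']_q\le CN^{-1/2}$.
\end{lemma}

\begin{proof}
In Lemma~\ref{hierarchy} the terms $\mathcal M_i$ define a Volterra operator with kernel bounded by $C(t-s)^{-1/2}$. The identity plus this operator is invertible for each norm $[\cdot]_q$. We invert it, multiply by $N^{n/2}$ and use \eqref{B}. This gives, for $n\ge1$ and with $\gamma_{-1}=0$,
\begin{equation}\label{fixed}
\gamma_n=\mathcal S_n\gamma_{n-2}+N^{-1/2}\,\mathcal T_n(\gamma_{n-1},\gamma_n,\gamma_{n+1})+\tilde{\mathcal Z}_n .
\end{equation}
Here $\mathcal S_n$ comes from the last term of \eqref{B} in the second sum of $\mathcal R_n$, and $\mathcal T_n$ collects the rest of $\mathcal R_n$. These are linear operators on symmetric functions. By Lemma~\ref{cancel} they are bounded from $[\cdot]_q$ to $[\cdot]_{\tilde q}$ whenever $1\le\tilde q<q<\infty$, uniformly in $N$.

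By \eqref{apriori} and \eqref{fixed}, $[\tilde{\mathcal Z}_n]_q\le C$ for every $q<p_0$. By \eqref{exit}, $[\tilde{\mathcal Z}_n]_1\le Ce^{-cN}$. Interpolation shows that $[\tilde{\mathcal Z}_n]_q$ is exponentially small for every $q<p_0$. So is $\gamma_0-1=-\PP(\tau\le t)$.

We now argue by induction on $m$. For $m=0$ take $\gamma_n'=0$ and use \eqref{apriori}. Suppose that decompositions of order $m$ are given for all $n$. Define new ones recursively in $n$ by $\gamma_{-1}^{\rm new}=0$, $\gamma_0^{\rm new}=1$ and
\[
\gamma_n^{\rm new}=\mathcal S_n\gamma_{n-2}^{\rm new}+N^{-1/2}\,\mathcal T_n(\gamma'_{n-1},\gamma'_n,\gamma'_{n+1}).
\]
These functions are bounded in every $[\cdot]_q$, and $[\gamma_1^{\rm new}]_q\le CN^{-1/2}$. Subtracting from \eqref{fixed} gives $[\gamma_n-\gamma_n^{\rm new}]_q\le CN^{-(m+1)/2}$ for all $q<p_0$. For given $n$ and $m$, only finitely many correlations are involved.
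\end{proof}

\subsection{Proof of Proposition \ref{local}}

Let $\Gamma=\Gamma(p)$. For $k\ge N/\Gamma^2$ the claim follows from Proposition~\ref{global}. For smaller $k$ we write
\[
u_{N,k}-1=(G_0-1)+\sum_{n=1}^3\ \sum_{P\subset[k],\,|P|=n}u_P+\sum_{P\subset[k],\,|P|\ge4}u_P,
\]
and estimate $\int\varphi_p$ of each piece separately. The first piece is exponentially small. By Lemma~\ref{tail}, the last one contributes at most $C(k/N)^{2p}\le Ck^2/N^2$.

For $n=1,2,3$, Lemma~\ref{low} with $m=7$ gives $u_{[n]}=g_n'+g_n''$, with
\[
\|g_n'\|^2_{L^2(\br^{\otimes n})}\le CN^{-\max(n,2)},\qquad\|g_n''\|_{L^p(\br^{\otimes n})}\le CN^{-(n+7)/2}.
\]
The projection $\prod_{i\le n}(1-E_i)$ is bounded on every $L^q$ and leaves $u_{[n]}$ unchanged. After applying it, we may assume that $g_n'$ has mean zero in each variable. The functions $g'_n(x_P)$ are then orthogonal, so
\[
\Big\|\sum_Pg_n'(x_P)\Big\|_{L^2}^2\le Ck^nN^{-\max(n,2)}\le C\frac{k^2}{N^2}.
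\]
The triangle inequality gives $\|\sum_Pg_n''(x_P)\|_{L^p}\le Ck^nN^{-(n+7)/2}\le CN^{-2}$. Using $\varphi_p(z)\le z^2$ for the first sum and $\varphi_p(z)\le|z|^p$ for the second, we obtain \eqref{phip}.\qed

\subsection{Optimality: proof of Proposition \ref{optimal}}

By \eqref{fixed}, $NG_2$ converges in $L^1$ to $\mathcal S_21$. For $\br\equiv1$ this limit is $\mathsf c(t,x_1-x_2)$, where
\[
\partial_t\mathsf c=2\Delta\mathsf c-2\udiv(K\star\mathsf c)-2\udiv K,\qquad\mathsf c(0)=0 .
\]
Choose $\zeta\in\mathbb Z^d\setminus\{0\}$ with $\hat V(\zeta)\ne0$. For $t>0$,
\[
\hat{\mathsf c}(t,\zeta)=-8\pi^2|\zeta|^2\,\hat V(\zeta)\int_0^te^{-8\pi^2|\zeta|^2(1+\hat V(\zeta))s}\,ds\ne0 .
\]
Consider
\[
W_k=\frac1k\sum_{i\ne j\le k}\cos\big(2\pi\zeta\cdot(x_i-x_j)\big)=\Big|\frac1{\sqrt k}\sum_{j\le k}e^{2\pi\mathrm i\,\zeta\cdot x_j}\Big|^2-1 .
\]
It has mean zero and is bounded in every $L^q$, $q<\infty$, uniformly in $k$. Moreover
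\[
\int W_k\,(u_{N,k}-1)=\frac{k-1}N\big(\hat{\mathsf c}(t,\zeta)+o(1)\big),
\]
where $o(1)$ does not depend on $k$. Hence $\|u_{N,k}-1\|_{L^q}\ge c_tk/N$ for a fixed $q\in(1,p)$. On the other hand, \eqref{phip} implies $\|u_{N,k}-1\|_{L^p}\le Ck/N$. Interpolating $L^q$ between $L^1$ and $L^p$ gives $\|u_{N,k}-1\|_{L^1}\ge c_tk/N$, with a smaller $c_t$. We conclude by \eqref{exit} and Pinsker's inequality.\qed

\section{Appendix: existence and uniqueness of the particle system}

We prove Proposition~\ref{wp}. For $V=\lambda\log|x|$ in the plane, much finer results are available \cite{FJ,FT,Ta2}. The first two steps adapt arguments from \cite{FJ,FT}, and the third is the perturbation method of Stroock and Varadhan \cite{SV}. Write $z_{ij}=x_i-x_j$. Let $\Sigma$ be the closed set of configurations with at most $N-2$ distinct positions.

\medskip
$\bullet$ {\em Step 1: No multiple collisions.} Suppose that $X$ solves \eqref{sys} on a random interval $[0,\zeta)$, with values in $\mathcal O\setminus\Sigma$. We claim that almost surely on $\{\zeta<\infty\}$, $X(t)$ does not converge to a point of $\Sigma$ as $t\uparrow\zeta$.

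Take a point of $\Sigma\cap\overline{\mathcal O}$, and partition the indices into the blocks $I$ on which its coordinates coincide. Then $m=\sum_I(|I|-1)\ge2$. Near this point let $\bar x_I$ be the barycenter of the block $I$, and set
\[
R=\sum_I\sum_{i\in I}|x_i-\bar x_I|^2 .
\]
We have $\Delta R=2dm$ and $|\nabla R|^2=4R$. The forces between different blocks are bounded, and symmetrizing within each block gives
\[
\mathcal LR\ge\sum_I(|I|-1)\Big(2d-\frac{A|I|}N\Big)-C\sqrt R .
\]
If $\mathcal O=\Omega_N$, all blocks have $|I|\le\delta N$, and the sum is at least $3m\ge6$. In the subcritical case $A$ can be replaced by $\lambda<2d$, so every term is non-negative. Either all blocks have $|I|\le\delta N$ and we argue as before, or the sum is at least $(\delta N-1)(2d-\lambda)\ge6$ for $N$ large.

In both cases $\mathcal L\log R=(\mathcal LR-4)/R\ge0$ in a small ball around the point, wherever $R>0$. Started from a rational time, and until $X$ leaves this ball, $\log R(X)$ is a local submartingale bounded above. It therefore cannot tend to $-\infty$. For each partition, countably many such balls cover the corresponding points. This proves the claim.

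\medskip
$\bullet$ {\em Step 2: A localized drift.} For $\eta>0$ take a continuous function $0\le\chi_\eta\le1$, equal to $1$ where $\operatorname{dist}(X,\Sigma)\ge\eta$ and to $0$ where $\operatorname{dist}(X,\Sigma)\le\eta/2$. Put $\beta^\eps=\chi_\eta b^\eps$ and $\beta^0=\chi_\eta b$. There is $\eta'>0$ such that, on the support of $\chi_\eta$, at most one pair has $|z_{ij}|<\eta'$. For that pair
\begin{equation}\label{beta}
|\beta^\eps_i|+|\beta_j^\eps|\le\frac{C_dA}{N|z_{ij}|}+C_\eta,
\end{equation}
and all the other components are bounded by $C_\eta$. Here $C_\eta$ may depend on $N$, but not on $\eps\ge0$.

Consider $h_a=\chi(z_{ij}/\eta')\,(|z_{ij}|^2+a^2)^{1/4}$ with $0<a<1$. For $d\ge2$,
\[
\Delta_z(|z|^2+a^2)^{1/4}\ge\tfrac14(|z|^2+a^2)^{-3/4}.
\]
If $N$ is large compared with $A$, \eqref{beta} therefore gives
\[
(\Delta+\beta^\eps\cdot\nabla)h_a\ge\tfrac14(|z_{ij}|^2+a^2)^{-3/4}-C_\eta .
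\]
Apply It\^o's formula and let $a\to0$. Every solution with drift $\beta^\eps$, $\eps\ge0$, satisfies
\begin{equation}\label{krylov}
\E\int_s^{s+1}\omega(X(t))\,dt\le C_\eta,\qquad\omega=1+\sum_{i<j}|z_{ij}|^{-3/2},
\end{equation}
for all $s\ge0$. Since $|\beta^\eps|^{3/2}\le C_\eta\,\omega$, the laws $P^\eps_x$ of the solutions started from $x$ are tight. Away from collisions, $\beta^\eps$ converges locally uniformly to the continuous function $\beta^0$. By the uniform integrability given by \eqref{krylov}, every limit point solves the equation with drift $\beta^0$.

\medskip
$\bullet$ {\em Step 3: Uniqueness for the localized drift.} Let $R_\mu=(\mu-\Delta)^{-1}$ for $\mu\ge1$, and let $|\phi|\le\omega$. Then $R_\mu\phi$ is bounded, and Gaussian bounds give
\[
|\nabla_ie^{t\Delta}\phi|\le t^{-1/2}\Big(C_N+C_d\sum_{j<l}(|z_{jl}|+\sqrt t)^{-3/2}\Big).
\]
Integrating against $e^{-\mu t}$, we obtain
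\[
|\nabla_iR_\mu\phi|\le C_N\mu^{-1/2}+C_d\sum_{j<l}\min\big(|z_{jl}|^{-1/2},\mu^{-1/2}|z_{jl}|^{-3/2}\big).
\]
We use the first entry of the minimum only when the close pair is multiplied by the singular term in \eqref{beta}. The operator $\mathcal B_\mu=\beta^0\cdot\nabla R_\mu$ then satisfies
\[
|\mathcal B_\mu\phi|\le\Big(\frac{C_dA}N+C_\eta\,\mu^{-1/2}\Big)\omega\le\frac\omega2,
\]
for $N\ge4C_dA$ and all large $\mu$.

Take any solution with drift $\beta^0$, a time $s$ and an event $\mathcal A$ in the filtration at time $s$. Set $\mathsf S\phi=\E[\ind_{\mathcal A}\int_s^\infty e^{-\mu(t-s)}\phi(X(t))\,dt]$. For $\phi\in C_b^2$, It\^o's formula gives
\[
\mathsf S\phi=\E[\ind_{\mathcal A}\,R_\mu\phi(X(s))]+\mathsf S\mathcal B_\mu\phi .
\]
By \eqref{krylov} and the monotone class theorem, this extends to Borel functions with $|\phi|\le C\omega$. Iterating, $\mathsf S\phi=\sum_{n\ge0}\E[\ind_{\mathcal A}\,R_\mu\mathcal B_\mu^n\phi(X(s))]$. By uniqueness of Laplace transforms, the finite-dimensional distributions of $X$ are determined by its initial law. In particular $P^\eps_x$ converges to a law $P_x$, which depends measurably on $x$.

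\medskip
$\bullet$ {\em Step 4: Removing the localization.} Let $\tau_\eta$ be the first time at which $\operatorname{dist}(X,\Sigma)\le\eta$. A solution of \eqref{sys} in $\mathcal O$, stopped at $\tau\wedge\tau_\eta$ and continued with the laws $P_x$, is a solution with drift $\beta^0$. Its law up to $\tau\wedge\tau_\eta$ is thus determined. By Step~1, almost surely $\tau_\eta>t\wedge\tau$ for $\eta$ small. This gives uniqueness.

The set of paths with $\tau\wedge\tau_\eta>t$ is open, and $\beta^\eps=b^\eps$ along these paths up to time $t$. Weak convergence gives
\[
\E[\phi(X(t));\,\tau\wedge\tau_\eta>t]\le\liminf_{\eps\to0}\E^\eps[\phi(X(t));\,\tau>t].
\]
Letting $\eta\to0$ proves the inequality in Proposition~\ref{wp}.

For existence, the laws stopped at $\tau\wedge\tau_\eta$ are consistent as $\eta$ decreases. They define a solution up to the time $\zeta=\sup_\eta(\tau\wedge\tau_\eta)$. We must exclude the event on which $\zeta<\infty$ and $\tau_\eta<\tau$ for all $\eta$. Since $K$ is odd, $\sum_i\phi(X_i)$ has a bounded drift whenever $\nabla^2\phi$ is bounded. Hence, on that event, the particles stay in a bounded set and the empirical measure converges as $t\uparrow\zeta$. The set of limit points of each $X_i$ is then finite and connected. So $X(t)$ converges, necessarily to a point of $\Sigma$, and Step~1 shows that the event is negligible.\qed

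\section*{Conclusion}

The threshold $\lambda=2d\sigma$ matters for the global existence of solutions, but it plays no role in the mean field limit. Propagation of chaos holds at the optimal rate as long as the limit is regular. The following questions are not addressed here.
\begin{itemize}
\item We have shown that the particles are very unlikely to explode before the equation does. Does their explosion time converge to the blow-up time of \eqref{MF}, and what is the limit afterwards?
\item Our constants depend on $T$. Can the rate $k/N$ be made uniform in time in the regimes studied in \cite{CRS}?
\item On $\R^d$, assumption \eqref{hyprho} allows polynomial and exponential tails but not Gaussian ones. Covering these would require different weights in Section~\ref{sec:cor}.
\end{itemize}

\end{document}
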